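\documentclass[11pt]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{inclaim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\week}{week}

\begin{document}
\title{Inventory Routing Is Hard to Approximate\\ in the Euclidean Plane}
\author{Claude}
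\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the inventory routing problem has no constant factor approximation algorithm unless $\mathrm{P}=\mathrm{NP}$, even in the Euclidean plane.
In this problem, $N$ customers with known demands are supplied from a depot over $T$ days.
The deliveries of a day cost the length of a tour, and goods that arrive early incur a holding cost.

The result holds with linear holding costs, and also in unweighted planar grids.
It answers the question of Nagarajan and Shi on inventory routing, which was posed for general metrics.
In contrast, the travelling salesman problem in the plane has an approximation scheme, and inventory routing on a line or a tree has a constant factor approximation.
\end{abstract}

\section{Introduction}

Inventory routing combines two classical decisions: when to replenish a stock, and how to route a vehicle.
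The first is the subject of the lot-sizing model of Wagner and Whitin~\cite{WW}, where a fixed charge per order is traded against the cost of storage.
In the \emph{inventory routing problem (IRP)} there are $N$ customers in a metric space, and the charge on each of $T$ days is the length of a tour from a depot through the customers supplied that day.
The problem has a large applied literature~\cite{CCL}.

Constant approximation factors are known in several restricted cases.
These include the joint replenishment problem~\cite{BBC}, tree metrics~\cite{CELS}, and general metrics when deliveries have to be periodic~\cite{FNR}.
For general metrics and unrestricted schedules, Nagarajan and Shi~\cite{NS} obtained a factor of $O(\log T/\log\log T)$ under polynomial holding costs.
Bosman and Olver~\cite{BO} improved this to $O(\log\log\min(N,T))$ under arbitrary holding costs.
Nagarajan and Shi singled out a constant factor, even for linear holding costs, as a main open question, and it is still listed as open in the recent work of Levi, Perakis and Zhang~\cite{LPZ}.
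For the related problem of submodular facility location, Elmachtoub, Natura and Neuwohner~\cite{ENN} have proved a doubly logarithmic lower bound.
Their argument hides structure in a submodular function and does not concern routing costs.

One might expect the plane to be much easier than a general metric.
There the travelling salesman problem has an approximation scheme~\cite{Arora,Mitchell}, and so does capacitated vehicle routing~\cite{FGMRS}.
Group TSP is hard to approximate in the plane~\cite{SS}, but a group may be an arbitrary set of points.
A demand in IRP has just one location and an interval of reasonable delivery days.
We show that this is already enough.

\begin{theorem}\label{thm:main}
For every constant $C$, it is NP-hard to approximate the inventory routing problem in the Euclidean plane within a factor of $C$.
This holds even if storing one unit for one day costs $1$, and all coordinates and demands are polynomially bounded integers.
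\end{theorem}

\begin{corollary}\label{cor:grid}
The same holds for every norm on $\mathbb{R}^2$, and for shortest path metrics of unweighted planar grid graphs.
\end{corollary}

In particular, unless $\mathrm{P}=\mathrm{NP}$, there is no constant factor in planar graphs, in doubling metrics, or in general metrics.
Since the line is a tree metric, dimension two is exactly where a constant factor becomes impossible.
The exponent of our reduction grows very quickly with $C$, and we do not claim a lower bound matching the upper bound of~\cite{BO}.

Several ideas in the proof come from elsewhere.
That a short curve is nearly straight at most scales is the principle behind Jones's travelling salesman theorem~\cite{Jones} and coarse differentiation (see~\cite{LR}).
That incidences between points and lines can make integral covers much larger than fractional ones was discovered by Alon~\cite{Alon}; see~\cite{HS} for optimal bounds on the associated $\eps$-nets, and~\cite{PLC} for the hardness of covering points by lines.
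We need a version of this phenomenon with labels, and prove it by a simple transference argument in the spirit of~\cite{CG}.
Our use of label cover follows the set systems of Lund and Yannakakis~\cite{LY} and the layered construction of Dinur, Guruswami, Khot and Regev~\cite{DGKR}.
Apart from standard probabilistic inequalities, the only result we import is the hardness of label cover.

\section{Preliminaries, model and outline of the proof}\label{sec:prelim}

Let $[k]=\{1,\dots,k\}$, and let $|pq|$ be the Euclidean distance between $p$ and $q$.
An instance of IRP specifies a demand for each customer on each day in $[T]$.
A demand of $d$ units on day $t$ can be met by a visit on any day $s\le t$, at holding cost $d\,(t-s)$.
We minimize the holding cost plus the total length of the daily tours.
Using trees in place of tours, as in~\cite{BO}, changes costs by a factor of at most two.
The depot is always the origin, and a \emph{tour} is a closed polygonal curve through it.

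Like~\cite{NS,BO}, we work with a covering problem.
An instance of \emph{tour cover over time} consists of a finite set $S$ of days and a set of \emph{requests} $(p,W)$, where $p$ is a point of the plane and the \emph{window} $W$ is a nonempty subset of $S$.
We require the windows to be laminar: any two are disjoint or nested.
A solution has one tour for each day, and visits each request on some day of its window.
Its cost is the total length of the tours.
The \emph{depth} of the instance is the size of a longest chain of windows.

\begin{theorem}\label{thm:gap}
For every integer $K\ge 40$, it is NP-hard to distinguish instances of tour cover over time with optimum at most $40|S|$ from those with optimum more than $K|S|$.
This holds for instances of depth bounded by a constant $D(K)$, whose points lie in $[0,1]^2$ and have a polynomially bounded common denominator.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:grid}]
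Take such an instance with $q$ requests, and add $S$ and all singletons to the windows.
They now form a tree with root $S$.
To a window $W$ at distance $j$ from the root, assign an interval $I_W$ of $(Kq|S|)^{D+2-j}$ calendar days.
Place the intervals of its children disjointly in the last $1/(Kq)$ fraction of $I_W$.
The horizon $T=|I_S|$ is polynomial.
Scale the plane by $T$ times the common denominator, and let $U$ be $|S|$ times this scaling factor.
For each request $(p,W)$, create a customer at $p$ with demand $KU/|I_W|$ on the last day of $I_W$.

Given a cover of length at most $40U$, run the tour of $t\in S$ on the last day of $I_{\{t\}}$.
Each customer pays at most $U/q$ for holding, so the total cost is at most $41U$.
Conversely, a schedule of cost less than $KU$ serves every customer inside its interval.
Map each calendar day to some element of the smallest window whose interval contains it, and concatenate the tours that have the same image.
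This is a cover of length less than $KU$.
The gap is therefore $K/41$.
The corollary follows because all norms on $\mathbb{R}^2$ are equivalent, and the metric of a grid graph is the $\ell_1$ metric.
\end{proof}

We now outline the proof of Theorem~\ref{thm:gap}.
Suppose that the tours of an instance cross the unit square from left to right.
Along these crossings we can place much smaller instances with larger windows, along their tours still smaller ones, and so on.
We call this \emph{stacking} (Section~\ref{sec:stack}).
Every scale receives a supply of passing tours, and the supply is paid for only once.
A solution that is $K$ times too long has, on average, only $K$ times the intended supply.
Detours at different scales add up, so at most scales it can afford very few.

Our first use of many scales is to force tours to be straight inside small squares, which we call \emph{tiles}.
Serving a tile then amounts to covering points by lines.
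In Section~\ref{sec:lines} we construct a configuration with one family of lines for each label in a set $R$, in which any small set of lines behaves like a short list of labels.
Section~\ref{sec:gadget} assembles such tiles into a \emph{gadget}.
We cannot put a hard instance of line cover in a tile: the number of scales needed grows with the precision of the configuration, and the size of a stack is exponential in the number of scales.
So the gadget has constant size, and hardness must come from the interaction of many copies.

This interaction is provided by \emph{switches} (Section~\ref{sec:reduction}).
Each point of a tile is lengthened to a short vertical bar carrying many requests.
A bar can be served by one tour running along it, or by many horizontal tours crossing it.
The horizontal tours go on to serve bars in a long row of gadgets, but there are enough of them for only a small fraction of the rows.
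Gadgets in a row must therefore leave roughly the same bars to the horizontal tours, and this is a consistency test on their labels.
We stack once more, so that the cost of the horizontal tours does not swamp that of the gadgets.
Section~\ref{sec:decode} extracts a good labelling from any short solution.

\section{Stacking covering instances}\label{sec:stack}

\begin{definition}
A \emph{patch} is an instance of tour cover over time with points in $[0,1]^2$, together with a positive integer $X$.
A \emph{sweep} gives each day a polygonal curve from $(0,0)$ to $(1,0)$ that contains, in order, $X$ designated horizontal \emph{runs}.
The $u$th run goes from $x=(u-1)/X$ to $x=u/X$ at a height in $[0,1]\cap\frac1X\Z$.
Every request must be visited on a day of its window, at a moment not interior to a run.
The sweep has \emph{overhead} $\gamma$ if the average length of its curves is at most $1+\gamma$.
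\end{definition}

We want to place the next patch along the runs of a sweep, without knowing the sweep.
We do so by using many vertical translates of the patch, whose runs together occupy every possible height.

Let $\Pi_1,\dots,\Pi_P$ be patches, where $\Pi_o$ has parameter $X_o$ and days $S_o=\{0,\dots,|S_o|-1\}$.
Starting from $\eps_0=1$ and $\cL_1=\{0\}$, define
\begin{gather*}
Y_o=4PX_o|S_o|,\qquad \sigma_o=\frac{\eps_{o-1}}{10^4P^2},\qquad \eps_o=\frac{\sigma_o}{Y_o},\\
\cL_{o+1}=\{y+u\eps_o:\ y\in\cL_o,\ u\in\Z,\ Y_o\le u<4PY_o\}.
\end{gather*}
The elements of $\cL_o$ are the \emph{lanes} of level $o$.

The \emph{stack} of $\Pi_1,\dots,\Pi_P$ is the following instance.
Its set of days $\cS$ consists of all integer tuples $(t_1,z_1,\dots,t_P,z_P)$ with $t_o\in S_o$ and $0\le z_o<4PY_o/|S_o|$.
An \emph{epoch} of level $o$ is the set of days with given values of $z_o,t_{o+1},z_{o+1},\dots,z_P$.
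It has $N_o|S_o|$ days, where $N_o$ is the number of prefixes $(t_1,z_1,\dots,t_{o-1},z_{o-1})$.
For each epoch of level $o$ and each lane $y\in\cL_o$, we place a row of $1/\sigma_o$ copies of $\Pi_o$, scaled by $\sigma_o$, with lower left corners
\[
(u\sigma_o,\ y+z_o|S_o|\eps_o),\qquad u=0,\dots,1/\sigma_o-1 .
\]
In these copies, a window $W\subseteq S_o$ becomes the set of days of the epoch with $t_o\in W$.
The resulting windows are laminar, and the depths of the patches add up.

Let $\cY_o=\bigcup_{y\in\cL_o}[y,y+\eps_{o-1}/2]$.

\begin{lemma}\label{lem:stack}
The stack has the following properties.
\begin{compactenum}[(i)]
\item $\cL_o\subseteq\eps_{o-1}\Z$ and $|\cL_o|\ge\frac34N_o$.
The copies of level $o$ lie in $[0,1]\times\cY_o$, and $\cY_{o+1}\subseteq\cY_o$.
\item If each $\Pi_o$ has a sweep with overhead $\gamma_o$, then the stack has a solution of cost at most $(3+\sum_o\gamma_o)|\cS|$.
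\end{compactenum}
\end{lemma}

\begin{proof}
Part (i) follows from $(4P+1)\sigma_o\le\eps_{o-1}/2$ and $|\cL_o|=(1-\frac1{4P})^{o-1}N_o$.

For (ii), start by giving every day the single run from $(0,0)$ to $(1,0)$.
We maintain the following invariant before step $o$.
The runs of all days lie over a common partition of $[0,1]$, with endpoints in $\eps_{o-1}\Z$.
Their heights depend only on the prefix $(t_1,\dots,z_{o-1})$.
Over each interval of the partition, every lane of $\cL_o$ is the height for some prefix.

In step $o$ we replace each run as follows.
Go up by $z_o|S_o|\eps_o$, follow consecutive copies of the curve of $t_o$ scaled by $\sigma_o$, and go back down.
By the invariant, this serves all copies of level $o$.
Then raise each new run by $t_o\eps_o$, joining its ends to their old positions by vertical segments.

Consider a new run that has height $h$ in the sweep, and comes from an old run at height $y$.
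It now lies at height $y+(hY_o+z_o|S_o|+t_o)\eps_o$.
Here $hY_o$ is a multiple of $|S_o|$ in $[0,Y_o]$ that does not depend on $z_o$.
So as $t_o$ and $z_o$ vary, the integer in parentheses takes every value in $[Y_o,4PY_o)$, which restores the invariant.

The step increases the average length by at most
\[
\frac{8P\sigma_o}{\eps_{o-1}}+\gamma_o+\frac{2X_o|S_o|\eps_o}{\sigma_o}\le\gamma_o+\frac1P .
\]
Later steps change only the interiors of runs, so requests remain served.
At the end, every day returns to the origin at cost $1$.
\end{proof}

\section{Points and lines}\label{sec:lines}

We construct a family of lines for each label $r\in R$.
For each $Z\subseteq R$ there will be points lying on lines of all labels outside $Z$.
We want any small set of lines to miss many of these points whenever $Z$ contains a certain short list of labels.
Lines can be concentrated in one region, so the list is allowed to vary between regions, which we call cells.

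A \emph{configuration} for $R$ consists of positive integers $n,M,\Lambda$ and $1/\theta\ge10$ with $n\mid M$, slopes $s_\nu\in[0,\theta]\cap\frac nM\Z$, and intercepts $c_{r,\nu}\in[0,1)\cap\frac1M\Z$, for $\nu\in[\Lambda]$ and $r\in R$.
Its \emph{sites} are the points of $\frac1n\Z\times\frac1M\Z$, and its \emph{$r$-lines} are
\[
y=s_\nu x+c_{r,\nu}+u\qquad(\nu\in[\Lambda],\ u\in\Z).
\]
Note that the slopes do not depend on the label.

\begin{lemma}\label{lem:lines}
Let $K_1$ be a positive integer, $k=40(K_1+2)$ and $\delta=2^{-k-2}$.
For every finite set $R$ there are a configuration, a finite set $\cC$ of cells, and a positive integer $I$ with the following property.
For at least half of the integers $0\le\beta<M/n$, the square $[\beta,\beta+1)\times[0,1)$ contains sites $p(C,Z,\iota)$, not necessarily distinct, for $C\in\cC$, $Z\subseteq R$ and $\iota\in[I]$, such that:
\begin{compactenum}[(i)]
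\item $p(C,Z,\iota)$ lies on an $r$-line for every $r\notin Z$.
\item Choose any at most $K_1\Lambda$ nonvertical lines and at most $K_1\theta\Lambda n$ sites.
Call a site \emph{free} if it is neither chosen nor on a chosen line.
Then at least $9/10$ of the cells $C$ have a set $R'\subseteq R$ with $|R'|\le k$ such that, for every $Z\supseteq R'$, the site $p(C,Z,\iota)$ is free for at least $\delta I$ indices $\iota$.
\end{compactenum}
\end{lemma}

It is essential that $k$ and $\delta$ do not depend on $R$.

\begin{proof}
Let $1/\eta$ be an integer that is large in terms of $K_1$ and $|R|$, and let $\theta=\eta^{|R|+1}$.
Next take a large integer $m$, and finally let $n$ tend to infinity through multiples of $m^2\,m!$.
Put $M=mn/\theta$ and $\Lambda=\eta M$.
Rescale the axes so that the sites are the integer points, and read $y$ modulo $M$.
In these coordinates, use each of the slopes $0,\dots,m-1$ for $\Lambda/m$ indices $\nu$, and choose all intercepts independently and uniformly in $\Z_M$.
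It suffices to show that a fixed $\beta$ works with probability at least $1/2$.

The square becomes a set $\Omega$ of $n$ consecutive columns, each a copy of $\Z_M$.
Each pair $(r,\nu)$ gives a line with one site in every column.
Cut $\Omega$ into squares of side $n/m^2$, and split each of these according to the residues of $x$ and $y$ modulo $m!$.
The parts are the cells.
They have equal size, and their number does not depend on $n$.
We write $\E_C$ for the average over all cells, and $\Var_C,\Cov_C$ for variance and covariance under the uniform distribution on the cell $C$.

Let $D_r(p)$ be the number of indices $\nu$ whose $r$-line contains $p$.
For $V\subseteq R$, let $B_V$ be the set of sites with $D_r\ge1$ for all $r\in V$.
The sites $p(C,Z,\iota)$ will list $B_{R\setminus Z}\cap C$, each element equally often, with $I=|C|!$.
Consider the following events, each required for all $V\subseteq R$ and $r\in R\setminus V$.
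\begin{compactenum}[(a)]
\item On every cell, $D_r$ has mean at most $(1+\theta)\eta$, and $B_V$ has density in $(0,2\eta^{|V|}]$.
\item On every nonvertical real line $\ell$, at most $2\eta^{|V|}n$ sites of $\Omega$ lie, for each label of $V$, on a line of that label not parallel to $\ell$.
\item The mean of $1_{B_V}\max(D_r-1,0)$ on $\Omega$ is at most $10|R|2^{|R|}\eta^{|V|+2}$.
Also, at most $\Lambda$ of the $|R|\Lambda$ pairs give the same line as another pair.
\end{compactenum}
A given site is in $B_V$ with probability between $(\eta/2)^{|V|}$ and $\eta^{|V|}$.
There are $O(n)$ intercepts.
Changing one of them changes the counts in (a) by $O(n)$, while a cell has $\Theta(n^2)$ sites.
It changes the count in (b) by $O(1)$: if $s$ is not the slope of $\ell$, then $y-sx$ takes distinct values on the sites of $\ell$, in a range shorter than $2M$.
Only polynomially many real lines contain two sites of $\Omega$.
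So by the bounded differences inequality, (a) and (b) hold with probability $1-o(1)$.
The two quantities in (c) have expectations at most $\eta^{|V|+2}$ and $|R|^2\eta\Lambda/m$, so (c) holds with probability at least $4/5$ by Markov's inequality.

We also need different labels to remain nearly independent after lines are deleted.
Given a set of deleted pairs, define $F_r$ and $U_V$ in the same way as $D_r$ and $B_V$, using only the remaining pairs.

\begin{inclaim}
With probability $1-o(1)$, for every set of deleted pairs and all $r\notin V$,
\[
\E_C\,\bigl|\Cov_C(1_{U_V},F_r)\bigr|\le2\theta\eta .
\]
\end{inclaim}

We first finish the proof, assuming (a)--(c) and the conclusion of the claim.
Part (i) holds by definition.
For (ii), delete each pair $(r,\nu)$ one of whose real lines was chosen.
By (c), at most $(K_1+1)\Lambda$ pairs are deleted.
Let $f_r(C)$ be the mean of $F_r/\eta$ on $C$, and let $q_r(C)=\max(1-f_r(C),0)$.
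By (a) we have $q_r\le1+\theta-f_r$, and so $\E_C\sum_rq_r(C)\le K_1+2$.

Let $\mu_V(C)$ be the density of $U_V$ in $C$, divided by $\eta^{|V|}$.
Since $1_{U_{\{r\}}}\ge F_r-\max(D_r-1,0)$, the claim and (c) give
\[
\mu_{V\cup\{r\}}(C)\ge(1-q_r(C))\,\mu_V(C)-e_{V,r}(C),
\]
where $e_{V,r}\ge0$ and $\E_C\,e_{V,r}\le(2+10|R|2^{|R|})\eta$.
If a site of $U_V$ lies on a chosen line $\ell$, then no remaining line through that site is parallel to $\ell$.
So by (b), the number of sites of $U_V$ that are not free is at most
\[
2K_1\Lambda\eta^{|V|}n+K_1\theta\Lambda n\le3K_1\eta^{|V|+1}|\Omega| .
\]
Sum these errors over all $V$ and $r$.
We find that, for every $V$, the free sites of $B_V$ have density at least
\[
\eta^{|V|}\Bigl(\prod_{r\in V}(1-q_r(C))-e(C)\Bigr)
\]
in $C$, where $e\ge0$ and $\E_C\,e\le2^{-k-1}/20$ if $\eta$ is small enough.

By Markov's inequality, at least $9/10$ of the cells have $\sum_rq_r\le k/2$ and $e\le2^{-k-1}$.
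For such a cell put $R'=\{r:q_r>1/2\}$, so that $|R'|\le k$.
If $V$ avoids $R'$, the product above is at least $4^{-k/2}$.
By (a), at least a $2^{-k-2}$ fraction of $B_V\cap C$ is then free, which proves (ii).

It remains to prove the claim.
Let $\psi:\Omega\to[-1,1]$ have mean zero on every cell, and let $g(s,c)$ be its mean on the line $y=sx+c$, for $0\le s<m$ and $c\in\Z_M$.
We first show that
\begin{equation}\label{eq:smooth}
\E_{s,c}\,g(s,c)^2\le4/\sqrt m .
\end{equation}
Define $G(x,y)=\E_s\,g(s,y-sx)$ on $\Z\times\Z_M$.
Then $\E g^2=\E_{p\in\Omega}\,\psi(p)G(p)\le(\E_C\Var_CG)^{1/2}$.
All cells have the same set of at most $4|C|$ difference vectors $v=(v_1,v_2)$, so
\[
\E_C\Var_CG\le2\max_v\,\E_{p\in\Omega}\,(G(p+v)-G(p))^2 .
\]
Fix $v$ and put $g_s(c)=g(s,c+v_2-sv_1)-g(s,c)$.
The last expectation equals
\[
\E_{s,s',c}\bigl[g_{s'}(c)\ \E_x\,g_s(c+(s'-s)x)\bigr].
\]
The terms with $s=s'$ contribute at most $4/m$.
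If $s\ne s'$, then $v_2-sv_1=(s'-s)t$ for an integer $t$ with $|t|\le n/m$, because $m!$ divides $v_1$ and $v_2$.
The average over $x$ therefore telescopes, and is at most $2/m$ in absolute value.
So the expectation is at most $8/m$, and \eqref{eq:smooth} follows.

Now fix $r\notin V$, and expose the lines of the labels in $V$.
Consider all functions $\psi$ obtained from some $1_{U_V}$ by subtracting its mean on each cell and then multiplying by a sign on each cell.
There are $O(2^{|R|\Lambda})$ of them.
For each, by \eqref{eq:smooth}, at most a $4/(\theta^2\sqrt m)$ fraction of all lines have $|g|>\theta$.
By the Chernoff bound, the probability that $\theta\Lambda$ of the $\Lambda$ independent $r$-lines do so is at most
\[
\bigl(11/(\theta^3\sqrt m)\bigr)^{\theta\Lambda}\le2^{-(|R|+1)\Lambda},
\]
if $m$ is large enough.
With probability $1-o(1)$ this happens for no $\psi$.
Whichever $r$-lines remain, we then have $\E_{p\in\Omega}\,\psi(p)F_r(p)\le2\theta\Lambda/M=2\theta\eta$.
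Taking the signs to be those of the covariances gives the claim.
\end{proof}

\section{The gadget}\label{sec:gadget}

Fix a configuration from Lemma~\ref{lem:lines}.
It is invariant under translation by $(M/n,0)$ and by $(0,1)$.
Call an integer $\beta$ \emph{good} if its residue modulo $M/n$ is one of those provided by the lemma.
A \emph{tile} of side $d$ is a translate of a square $[\beta,\beta+1)\times[0,1)$ with $\beta$ good, scaled by $d$, together with its sites and lines.

Fix also a positive integer $L$, and put $\lambda=1/(8L)$ and $H=L/\theta$.
Each site of a tile is the left end of a horizontal \emph{bar} of length $\lambda d/n$.
To put $F$ \emph{marks} on a bar means to cut it into $F$ equal parts and mark their left ends.

The gadget has $H$ stages of tiles.
A single stage already offers work for a constant length per day, yet one set of tours of constant average length handles all the stages.
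The function $F$ in the next lemma lets us demand as many marks as we will need.

\begin{lemma}\label{lem:gadget}
Let $F$ be any function from positive integers to positive integers.
There is a set $\cD$ of days and, for each stage $i\in[H]$, a partition of $\cD$ into \emph{weeks}, each partition refining the next.
Each week of stage $i$ has a set of tiles in $[0,1]^2$, with rational corners and side $d_i$, where $1/d_i$ is an integer.
The following hold.
\begin{compactenum}[(i)]
\item The centres of the tiles of one week are at least $20d_i$ apart.
Stage $i$ has at least $10^{-4}|\cD|/(\Lambda d_i)$ tiles in total.
\item For a week of stage $i$, count its days and the tiles of all weeks of stages at most $i$ that it contains.
Let $\rho_i$ be the largest such count.
Put $F(\rho_i)$ marks on every bar of stage $i$, and let $\zeta_i$ be their spacing.
Then $d_{i+1}\le10^{-4}\zeta_i$.
\item For any labels $r_1,\dots,r_H\in R$, there are tours of total length at most $17|\cD|$, one for each day, with the following property.
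If a site of a tile of stage $i$ lies on an $r_i$-line, then each mark on its bar is visited during the week of the tile.
\end{compactenum}
\end{lemma}

\begin{proof}
We stack $1/\theta$ patches with $L$ stages each.
We first describe one patch, in its own coordinates, with stages $g\in[L]$.

Let $d_0=4\theta$, and choose $d_1,\dots,d_L$ in turn.
We require that $1/d_g$ is an integer, that $20M$ divides both $\theta/d_g$ and $d_{g-1}/d_g$, and that $d_g\le\theta d_{g-1}/(6nL)$.
Subject to this, $d_g$ can be as small as we like.
The days are the integer tuples $(\nu,i_1,\dots,i_L)$ with $\nu\in[\Lambda]$ and $0\le i_g<d_{g-1}/d_g$.
A week of stage $g$ is given by fixing $i_{g+1},\dots,i_L$, and has $4\theta\Lambda/d_g$ days.
Its \emph{offset} is $\omega_g=i_{g+1}d_{g+1}$, with $\omega_L=0$.

The projections of the bars of one stage to the $x$-axis will cover length at most $\lambda$.
So if $d_g$ is small, those of earlier stages meet at most a quarter of the intervals $[\beta d_g,(\beta+1)d_g]\subseteq[0,1]$.
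Among the remaining good $\beta$, keep those in the most popular residue class modulo $20$.
There are at least $1/(80d_g)$ of them.
For each week, scale the configuration by $d_g$ and raise it by $\omega_g$.
Take as its tiles the squares with lower left corners $(\beta d_g,\beta'd_g+\omega_g)$, where $\beta$ was kept, $20\mid\beta'$, and $2\theta\le\beta'd_g<3\theta$.
The week has at least $\theta/(1600d_g^2)$ tiles, which is $1/(6400\Lambda d_g)$ per day.

Given labels $r_1,\dots,r_L$, associate with each day the lines
\[
\ell_g(x)=s_\nu x+\sum_{f\le g}(c_{r_f,\nu}+i_f)\,d_f+\omega_g\qquad(g\in[L]).
\]
An $r_g$-line through a site of a tile has the form $y=s_\nu x+(c_{r_g,\nu}+u)d_g+\omega_g$, with $\theta-d_g\le ud_g\le3\theta$.
The sum $\sum_{f<g}c_{r_f,\nu}d_f$ is a multiple of $d_g$ in $[0,2d_1]$.
Within a week, $\sum_{f\le g}i_fd_f$ runs through all multiples of $d_g$ in $[0,4\theta)$.
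So this $r_g$-line is $\ell_g$ for some day of the week.

Let each day travel from left to right, changing height only when it reaches the projection of a bar.
If that bar has stage $g$ and starts at $x_0$, the day moves to height $\ell_g(x_0)$.
Projections of bars of different stages are disjoint, so all the marks required in (iii) are visited.
This is a sweep if $X$ is a common denominator of $d_L/M$ and of the coordinates of all marks.
All heights are in $[0,6\theta]$, the slope of $\ell_L$ is at most $\theta$, and $|\ell_g-\ell_L|\le3d_{g+1}$ for $g<L$.
Hence the overhead is at most
\[
12\theta+\theta+\sum_{g<L}\frac n{d_g}\cdot6d_{g+1}\le14\theta .
\]

Now stack $1/\theta$ such patches, treating weeks as windows, and number the stages consecutively.
The geometry of the stack does not depend on the labels.
Lemma~\ref{lem:stack} gives (iii).
It also gives (i), since $\frac34\cdot\frac1{6400}\ge10^{-4}$.

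For (ii), we make the choices in the order of the stages.
If stage $i$ is stage $g$ of patch $o$, then $\rho_i$ is determined by the earlier patches and the first $g$ stages of patch $o$.
So $\zeta_i$ is known before the next side is chosen, and we take that side small enough.
When the next stage is in a new patch, its side is at most $\sigma_{o+1}\le10^{-4}\sigma_o/X_o\le10^{-4}\zeta_i$.
\end{proof}

From now on the gadget is reflected in the line $y=x$.
Its bars are then vertical, and Lemma~\ref{lem:lines}(ii) applies to nonhorizontal lines.

\section{Reducing from label cover}\label{sec:reduction}

\subsection{Label cover and the constants}

A \emph{label cover} instance is a bipartite graph with sides $A$ and $B$, two alphabets $\cA$ and $\cB$, and a map $\pi_{ab}:\cA\to\cB$ for each edge $ab$.
A labelling assigns labels from $\cA$ to $A$ and from $\cB$ to $B$.
It satisfies $ab$ if $\pi_{ab}$ maps the label of $a$ to that of $b$.

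\begin{theorem}[\cite{ALMSS,Raz}; see~\cite{Feige} for regularity]\label{thm:lc}
For every $\eps>0$ there are alphabets $\cA,\cB$ and integers $d_A,d_B$ for which the following is NP-hard.
Given an instance with all degrees in $A$ equal to $d_A$ and all degrees in $B$ equal to $d_B$, decide whether some labelling satisfies all edges, or none satisfies more than an $\eps$ fraction.
\end{theorem}

Colour $B$ greedily with $\chi=d_Ad_B$ colours, so that the neighbours of any vertex of $A$ have distinct colours.
For an integer $Q$ fixed below, replace the instance by disjoint copies indexed by $(c,z)\in\Z_\chi\times\Z_Q$, and shift the colours cyclically by $c$ in copy $(c,z)$.
This does not change the satisfiable fraction.
Write $z(b)$ for the second index of the copy containing $b$, and call copies of a vertex \emph{twins} if they differ only in this index.
All colour classes now have the same size $h$, and each splits into classes of $Q$ twins.
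The ratio $\alpha=|A|/h=d_B^2$ is a constant.

Given $K$, we fix constants in the following order.
\begin{compactenum}[1.]
\item $K_1=10^9K$, and $k,\delta$ as in Lemma~\ref{lem:lines}.
\item An integer $Q\ge K_1(k+1)/\delta$, and $\eps=1/(3(k+1)^4Q^{2k})$.
\item The alphabets and degrees of Theorem~\ref{thm:lc}, and a configuration for $R=\cA^k$.
\item A number $\kappa>0$, small enough in terms of $M$ for Lemma~\ref{lem:visits} below.
\item An integer $L\ge K_1\Lambda/\kappa$. This determines $\lambda\le\kappa$ and $H$. Put $J=kH+1$.
\item The gadget of Lemma~\ref{lem:gadget}, for the function $F$ described next.
\end{compactenum}

\subsection{The patch}

Each copy of the gadget will belong to a tuple of $J$ edges $a_1b_1,\dots,a_Jb_J$.
Stage $i$ uses the $k$ edges numbered $j_i+1,\dots,j_i+k$, where $j_i=(i-1)k+1$.
For $0\le l\le k$ let $R_l=\cB^l\times\cA^{k-l}$.
Given the tuple and the stage, let $\pi_l:R\to R_l$ apply the maps of the first $l$ of these $k$ edges to the first $l$ coordinates.

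\paragraph{Switches.}
A \emph{switch} $e$ consists of a tile of the gadget, a cell $C\in\cC$, a \emph{layer} $0\le l\le k$, a function $\varphi:R_l\to\Z_Q$, and an index $\iota\in[I]$.
Let $\week(e)$ be the week of the tile, and put $j(e)=j_i+l$, where $i$ is its stage.
Order the switches by stage, then by layer, and otherwise arbitrarily.
Then $j(e)$ is nondecreasing.
Write $e'\prec e$ if $e'$ comes before $e$ and $\week(e')\subseteq\week(e)$.
Define the \emph{size} $n_e$ recursively as the least power of two with
\begin{equation}\label{eq:size}
n_e\ge4K_1\Lambda\qquad\text{and}\qquad n_e\ge Q\alpha^J\Bigl(|\week(e)|+\sum_{e'\prec e}n_{e'}\Bigr).
\end{equation}
The number of switches per tile is known before the gadget is built.
So for $e$ of stage $i$, this recursion bounds $n_e$ by a function of $\rho_i$ that does not depend on the gadget.
We take $F$ to be such a function, with powers of two as values.
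Every bar in the tile of $e$ then has $n_e$ marks spaced at $1/n_e$ times its length.

\paragraph{Days and windows.}
The set $S$ of days of the patch contains
\begin{compactitem}
\item a \emph{local day} $(t,a_1,\dots,a_J)$ for each $t\in\cD$ and $a_1,\dots,a_J\in A$;
\item $n_eh^j/Q$ \emph{switch days} for each switch $e$ and each suffix $a=(a_{j+1},\dots,a_J)$, where $j=j(e)$.
\end{compactitem}
The window $W(e,a)$ consists of the local days with $t\in\week(e)$ and the switch days of all $e'\preceq e$, in both cases restricted to those whose tuple ends in $a$.
These windows are laminar, because two switches with intersecting weeks are comparable under $\preceq$.
By \eqref{eq:size} and $|A|=\alpha h$,
\begin{equation}\label{eq:window}
|W(e,a)|\le2n_eh^{j(e)}/Q .
\end{equation}

Divide $S$ into \emph{groups}: one for the local days of each $t\in\cD$, and one for the switch days of each $e$.
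The size of each group is a constant multiple of $h^J$.
Let $f>0$ be the smallest fraction of $S$ taken up by a group.
Choose a constant integer $w\ge3$ such that
\[
\gamma:=\frac{h^J|\cD|}{w|S|}\le f,\qquad\text{and put}\qquad P=\lceil1/\gamma\rceil .
\]
Thus $f$, $\gamma$ and $P$ are constants.

\paragraph{Boxes.}
Let $\Gamma$ be a sufficiently large constant multiple of $\chi d_B^Jh$, and put $w_j=\Gamma^{J+1-j}w$.
We define nested rectangles, called \emph{$j$-boxes}, of width $w_j$ and height at most $w_j$.
The patch is a single $0$-box.

For $1\le j\le J$, a $(j-1)$-box contains $h$ rows, at heights $0,2w_j,4w_j,\dots$, each consisting of $\Gamma$ adjacent $j$-boxes.
Its width is divided into $\chi$ equal \emph{slots}, one for each colour.
In each slot, match the rows with the $h$ vertices of that colour, and give every $j$-box the vertex $b_j$ of its row and slot.
A $j$-box and its ancestors thus determine $b_1,\dots,b_j$.
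Two $j$-boxes over the same $x$-interval are at least $w_j$ apart.

A $J$-box is one row of $\Gamma$ \emph{frames} of width $w$ and height $3$.
It is divided into $d_B^J$ equal slots, one for each tuple $(a_1,\dots,a_J)$ with every $a_j$ adjacent to $b_j$.
Each frame contains a copy of the gadget, translated by $(1,1)$ from the lower left corner of the frame.

\paragraph{Requests.}
Consider a frame with edges $a_1b_1,\dots,a_Jb_J$, and a switch $e$ with data $C,l,\varphi,\iota$ and $j=j(e)$.
Let
\begin{equation}\label{eq:type}
Z=\{r\in R:\ \varphi(\pi_l(r))=z(b_j)\}.
\end{equation}
In the tile of $e$, put $n_e$ requests on equally spaced marks of the bar of $p(C,Z,\iota)$, all with window $W(e,(a_{j+1},\dots,a_J))$.

Finally, scale the patch by $1/w_0$.
Let $X=O(w_0)$ be a multiple of $w_0$ and a common denominator of all tile sides and all coordinates of marks.
The reduction outputs the stack of $P$ copies of this patch, with days $\cS$.
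Since $J$ and $P$ are constants, its size and the common denominator of its points are polynomial in $h$.
Its depth is at most $P$ times the number of switches.

\subsection{Cost analysis for satisfiable instances}

\begin{lemma}\label{lem:yes}
If some labelling satisfies all edges, then the stack has a solution of cost at most $40|\cS|$.
\end{lemma}

\begin{proof}
We may assume that twins have equal labels.
We construct a sweep of the patch with overhead $18\gamma$.
This suffices by Lemma~\ref{lem:stack}, since $\gamma P\le2$.

Every day moves from left to right, selecting a row in each slot of each box it enters.
To \emph{follow $a_j$} means to select, in each slot of a $(j-1)$-box, the row of the neighbour of $a_j$ with that colour, or any row if there is none.

A local day $(t,a_1,\dots,a_J)$ follows $a_1,\dots,a_J$, and crosses frames at height $1$.
It reaches every frame with its tuple.
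There it makes the closed tour of $t$ from Lemma~\ref{lem:gadget}(iii), where $r_i$ consists of the labels of $a_{j_i+1},\dots,a_{j_i+k}$.

Next consider a switch $e$ of stage $i$, with $j=j(e)$, and a suffix $(a_{j+1},\dots,a_J)$.
Split its switch days into $h^{j-1}\cdot h/Q$ teams of $n_e$ days.
A team is indexed by $j-1$ row numbers, which it uses in the boxes of the first $j-1$ steps, and by the number of a twin class within a colour class.
In each slot of a $(j-1)$-box, it selects the twin $b_j$ in its class for which
\begin{equation}\label{eq:on}
z(b_j)=\varphi\bigl(\text{the labels of }b_{j_i+1},\dots,b_j,\,a_{j+1},\dots,a_{j_i+k}\bigr).
\end{equation}
Exactly one twin qualifies.
Inside the $j$-box the team follows $a_{j+1},\dots,a_J$.
In a frame whose tuple has this suffix, its members cross at the heights of the $n_e$ requests of $e$.
They cross other frames at height $1$.

To check feasibility, take a frame and a switch $e$, and let $Z$ be as in \eqref{eq:type}.
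If $r_i\notin Z$, then the site lies on an $r_i$-line, and the local days serve the requests.
If $r_i\in Z$, then \eqref{eq:on} holds because all edges are satisfied, and a team of $e$ serves them.

There are $h^Jw_0/w$ frames, so the closed tours contribute at most $17\gamma$ to the overhead.
The rest is vertical movement.
A day changes its row number at most once per slot.
In the $(j-1)$-boxes this costs at most $\chi\cdot2hw_j/w_{j-1}=2\chi h/\Gamma$ per unit of width.
Changes of height between frames cost at most $3d_B^J/(\Gamma w)$, and the final return to height zero costs at most $2h/\Gamma$.
The total is $O(h/\Gamma)$, which is at most $\gamma$ by the choice of $\Gamma$.
\end{proof}

\section{Decoding a short solution}\label{sec:decode}

Fix a solution of the stack of cost at most $K|\cS|$.
We will find a labelling that satisfies more than an $\eps$ fraction of the edges.
Together with Lemma~\ref{lem:yes}, this proves Theorem~\ref{thm:gap}.

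From here on, lengths are measured in the stack.
A tile now has a level $o\in[P]$ as well as a stage $i\in[H]$, and we write $d$ for its side.
Our \emph{random tile} is obtained by choosing $o$ and $i$ uniformly, and then a uniform tile of this level and stage.
The last step amounts to independent uniform choices of an epoch, a copy of the patch in it, a frame of the patch, and a stage $i$ tile of the gadget.
Choosing a frame in turn amounts to choosing $J$ independent uniform edges and, independently, a position within the slot at each step of the nesting.

Lemmas~\ref{lem:stack}(i) and~\ref{lem:gadget}(i) show that each level and stage has at least $\frac34\cdot10^{-4}\gamma|\cS|/(\Lambda d)$ tiles.
As $\gamma P\ge1$, every nonnegative function $\xi$ on tiles satisfies
\begin{equation}\label{eq:avg}
\E\,\xi\le\frac{2\cdot10^4\,\Lambda}{H|\cS|}\sum_{\text{all tiles}}d\,\xi .
\end{equation}

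\subsection{Tours are mostly straight}

A \emph{triple} consists of three points $p,q,r$ in this order on a tour.
Its \emph{arc} is the part of the tour from $p$ to $r$, and its \emph{bend} is $|pq|+|qr|-|pr|$.

\begin{lemma}\label{lem:bend}
Consider finitely many families of triples on a tour, such that the arcs within each family have disjoint interiors.
Suppose that the bends in family $t$ lie in $[10\beta_{t+1},\beta_t]$, where $\beta_{t+1}\le\beta_t/10$.
Then the sum of all bends is at most twice the length of the tour.
\end{lemma}

\begin{proof}
Build an inscribed polygon by inserting the triples, one family after another.
Call a triple \emph{blocked} if the interior of its arc contains a point of a triple from an earlier family.
Inserting an unblocked triple lengthens the polygon by at least its bend, so the unblocked bends sum to at most the length of the tour.
A triple of family $t$ blocks at most three triples in each later family.
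Their bends sum to at most $\frac{10}3\beta_{t+1}$, which is at most a third of its own.
So blocked triples account for at most a third of the total.
\end{proof}

The windows used in a tile form a chain, and we call the largest one the window of the tile.
Take the closed disc of radius $5d$ around the centre of the tile.
A \emph{visit} to the tile is a maximal arc in this disc, of the tour of a day in this window, that contains a mark of the tile.

Visits to tiles of the same level and stage are disjoint.
Indeed, two such tiles whose windows share a day belong to the same epoch.
They lie in different frames or belong to the same week, and in both cases their discs are disjoint.

A visit is \emph{bent} if it contains a triple of bend at least $\kappa d$.
Otherwise, it is \emph{steep} if the chord joining its ends is within $45^\circ$ of the vertical, and \emph{flat} if not.
The \emph{span} of a visit on a bar is the largest distance between marks of that bar which it contains, or zero if there are none.

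\begin{lemma}\label{lem:visits}
If $\kappa$ is small enough in terms of $M$, and $\lambda\le\kappa$, then the following hold.
\begin{compactenum}[(i)]
\item A steep visit has vertical extent at least $6d$.
The sites whose marks it contains lie on one nonhorizontal line.
\item A flat visit crosses the vertical strip of width $2d$ centred on the tile.
If it has span $s>0$ on the bar of a site $p$, then it contains a triple of bend at least $s/10$ whose arc stays within distance $d/(3M)$ of $p$.
\end{compactenum}
\end{lemma}

\begin{proof}
Rescale so that $d=1$, and let $o(1)$ refer to $\kappa\to0$.
A visit that is not bent stays within $o(1)$ of its chord.
So the chord passes within distance $1$ of the centre, and extends at least $\sqrt{24}$ to each side of its point closest to the centre.
This gives the first assertions of (i) and (ii).

The sites lie on a square lattice of spacing $1/M$, and bars have length $o(1)$.
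Sites of the tile within $o(1)$ of one line are collinear, since a nondegenerate lattice triangle has area at least $1/(2M^2)$.
If the line is steep, no two of them have the same height.
This proves (i).

For (ii), let $q,q'$ be marks attaining the span, in the order visited.
The arc between them stays within $o(1)$ of $p$, since the visit is not bent.
Let $q''$ be the next point of the visit at distance $1/(3M)$ from $p$.
The polygon from the start of the visit through $q'$ and $q''$ to its end exceeds the chord in length by at most $2\kappa$.
So $q''-q'$ makes an angle $o(1)$ with the chord, and hence at least $40^\circ$ with the vertical.
With $s'=|q'q''|\ge s$, the bend of $(q,q',q'')$ is
\[
\frac{(s+s')^2-|qq''|^2}{s+s'+|qq''|}\ge\frac{2ss'(1-\cos40^\circ)}{2(s+s')}\ge\frac s{10}.\qedhere
\]
\end{proof}

Call a site \emph{spoiled} if the spans of the flat visits on its bar sum to more than a quarter of the length of the bar.

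We must also distinguish flat visits that belong to long horizontal movements from those created locally.
A \emph{$u$-slab} is a strip $[ju,(j+1)u]\times\mathbb{R}$ with $j\in\Z$.
A \emph{$u$-traversal} is an arc of a tour that joins the two sides of a $u$-slab and otherwise stays in its interior.
Let $\tau(u)$ be $u$ times the number of $u$-traversals in the solution, so $\tau(u)\le K|\cS|$.
If $u/u'$ is an integer, a $u$-traversal contains a $u'$-traversal of each of the $u/u'$ slabs inside its own.
In particular, $\tau(u')\ge\tau(u)$.

Fix a level $o$ and a stage, and let $\hat w_j=\sigma_ow_j/w_0$ be the width of a $j$-box.
In the sequence
\[
\sigma_o=\hat w_0,\ \hat w_1,\ \dots,\ \hat w_J,\ d,\ \sigma_{o+1},
\]
each term is an integer multiple of the next; here $\sigma_{P+1}$ is given by the same formula as the other $\sigma_o$.
Call all $\sigma_o$-traversals \emph{primary}.
Going along the sequence, select inside each primary traversal one traversal of each narrower slab, and call these primary too.
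The number of $d$-traversals that are not primary is then
\begin{equation}\label{eq:extra}
\frac{\tau(d)-\tau(\sigma_o)}d\le\frac{\tau(\sigma_{o+1})-\tau(\sigma_o)}d .
\end{equation}
For each tile, fix a $d$-slab containing its centre.
Every flat visit contains a traversal of this slab.
Fix one, and call the visit \emph{extra} if that traversal is not primary.

\begin{lemma}\label{lem:clean}
With probability at least $0.98$, the random tile is \emph{clean}: it has no bent visit, at most $K_1\theta\Lambda n$ spoiled sites, at most $K_1\Lambda$ steep visits, and at most $K_1\Lambda$ extra visits.
\end{lemma}

\begin{proof}
We bound $\sum d\,\xi$ for each of the four counts $\xi$.

Take a triple of bend at least $\kappa d$ from each bent visit.
Form one family for each level and stage, in lexicographic order.
If $\zeta$ is the spacing of the marks, the bends in a family lie in $[\zeta/10,20d]$.
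The tiles of the next family have side at most $10^{-4}\zeta$, by Lemma~\ref{lem:gadget}(ii) or because $\sigma_{o+1}\le10^{-4}\sigma_o/X$.
So Lemma~\ref{lem:bend} applies with $\beta_t=20d$, and for bent visits $\sum d\,\xi\le2K|\cS|/\kappa$.

The same argument applies to the triples given by Lemma~\ref{lem:visits}(ii), one for each flat visit and each bar on which it has positive span.
Their arcs are disjoint within a family, since sites are at least $d/M$ apart.
A spoiled site contributes total bend at least $\lambda d/(40n)=d/(320Ln)$.
So for spoiled sites $\sum d\,\xi\le640LnK|\cS|$.

A steep visit of level $o$ lies at heights in $\cY_o$.
The set $\cY_{o+1}$ occupies at most half of each interval of the grid $\eps_o\Z$, and $\eps_o\le d$.
So by Lemma~\ref{lem:visits}(i), the visit has length at least $d$ at heights in $\cY_o\setminus\cY_{o+1}$.
These sets of heights are disjoint for different $o$.
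Each stage, taken over all levels, therefore contributes at most $K|\cS|$, and for steep visits $\sum d\,\xi\le HK|\cS|$.
The same bound holds for extra visits, since \eqref{eq:extra} telescopes over $o$.

By \eqref{eq:avg} and $H=L/\theta\ge K_1\Lambda/\kappa$, the four expectations are at most
\[
4\cdot10^4K/K_1,\qquad 1.28\cdot10^7K\theta\Lambda n,\qquad 2\cdot10^4K\Lambda,\qquad 2\cdot10^4K\Lambda .
\]
As $K_1=10^9K$, Markov's inequality finishes the proof.
\end{proof}

\subsection{Few switches are on}

\begin{definition}
Consider a copy of the patch, a switch $e$ with $j=j(e)$, a $j$-box, and a suffix $a=(a_{j+1},\dots,a_J)$.
The switch is \emph{on} for this box and suffix if the tours of the days in $W(e,a)$ contain at least $n_e/2$ traversals of the $\hat w_j$-slab of the box that meet the box.
\end{definition}

A frame determines a box and a suffix for every switch, so we can speak of a switch being on in a frame.
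Its state does not depend on $a_1,\dots,a_j$ or on $b_{j+1},\dots,b_J$.
In a clean tile, choose the spoiled sites, and one line for each steep visit as in Lemma~\ref{lem:visits}(i).
This defines the free sites of Lemma~\ref{lem:lines}(ii).

\begin{lemma}\label{lem:forced}
In a clean tile, every switch whose requests lie on the bar of a free site is on.
\end{lemma}

\begin{proof}
The $n_e$ requests are all served by flat visits of days in $W(e,a)$.
A visit that serves $t$ of them has span at least $(t-1)/n_e$ times the length of the bar.
Since the site is not spoiled, there are at least $3n_e/4$ such visits.
By \eqref{eq:size}, at most $n_e/4$ of them are extra.
The others contain distinct primary traversals of the same $d$-slab.
These lie in distinct $\hat w_j$-traversals, all of which meet the box.
\end{proof}

A solution could spend a large share of its length on a rare group of days.
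The next lemma shows that it cannot do this at many levels.
Call an epoch of level $o$ \emph{balanced} if, for every group, the days of the epoch with $t_o$ in that group have average tour length at most $100K$.

\begin{lemma}\label{lem:balanced}
With probability at least $0.98$, the epoch of the random tile is balanced.
\end{lemma}

\begin{proof}
Choose a uniform day, and reveal in turn $z_P$, the group of $t_P$, then $t_P$, then $z_{P-1}$, the group of $t_{P-1}$, and so on.
The conditional expectation of the length of its tour is a nonnegative martingale of mean at most $K$.
By Doob's inequality, it ever exceeds $100K$ with probability at most $0.01$.

The epoch of level $o$ is known once $z_o$ is revealed.
If it is unbalanced and the martingale has not yet exceeded $100K$, then the martingale does so at the next step with probability at least $f$.
So the expected number of unbalanced epochs containing the day is at most $0.01/f+0.01P\le0.02P$.
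\end{proof}

\begin{lemma}\label{lem:few}
Fix a balanced epoch and a switch $e$.
In a uniformly random frame of the epoch, $e$ is on with probability at most $1100K/Q$.
\end{lemma}

\begin{proof}
Let $j=j(e)$.
The frame determines a uniform pair of a $j$-box of the epoch and a suffix, and there are $|\cL_o|h^j|A|^{J-j}/\hat w_j$ such pairs.
The windows $W(e,a)$ partition a union of groups.
So by \eqref{eq:window}, the tours of their days in this epoch have total length at most
\[
100K\cdot N_o\,|A|^{J-j}\cdot2n_eh^j/Q .
\]
The boxes of the epoch in one slab are at least $\hat w_j$ apart.
A traversal of length $\ell$ therefore meets at most $1+\ell/\hat w_j\le2\ell/\hat w_j$ of them.
Since $|\cL_o|\ge\frac34N_o$, the average number of traversals counted for a pair is at most $550Kn_e/Q$.
Now apply Markov's inequality.
\end{proof}

\subsection{The labelling}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
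Choose a random tile, of stage $i$ say, and an independent uniform cell $C$.
For each layer $l$, let $\mathcal{T}_l$ be the set of functions $\varphi:R_l\to\Z_Q$ such that at least $\delta I$ of the $I$ switches of this tile with data $C,l,\varphi$ are on.
Call $\mathcal{T}_l$ \emph{sparse} if it contains at most half of all functions.
Given a balanced epoch, Lemma~\ref{lem:few} and two applications of Markov's inequality show that $\mathcal{T}_l$ fails to be sparse with probability at most $2200K/(Q\delta)\le0.01/(k+1)$.
By Lemmas~\ref{lem:clean} and~\ref{lem:balanced}, the following event $\mathcal{E}$ thus has probability at least $1/2$: the tile is clean, the cell has a set $R'$ as in Lemma~\ref{lem:lines}(ii), and all of $\mathcal{T}_0,\dots,\mathcal{T}_k$ are sparse.

We turn a sparse $\mathcal{T}_l$ into a short list of labels.
Let $j=j_i+l$.
A \emph{certificate} is a set of at most $k$ elements of $R_l$ such that every function equal to $z(b_j)$ on this set belongs to $\mathcal{T}_l$.
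Certificates are nonempty, by sparsity.
If there are $t$ pairwise disjoint certificates, then a random function lies outside $\mathcal{T}_l$ with probability at most $(1-Q^{-k})^t$, and so $t\le Q^k$.
Let $\Phi_l$ be the union of a maximal family of pairwise disjoint certificates, selected by a fixed rule.
Then $|\Phi_l|\le kQ^k$, and $\Phi_l$ meets every certificate.
If $\mathcal{T}_l$ is not sparse, let $\Phi_l$ consist of one fixed label.
In either case, $\Phi_l$ depends on the edges of the frame only through $b_1,\dots,b_j$ and $a_{j+1},\dots,a_J$.

Suppose that $\mathcal{E}$ occurs.
If $\varphi$ equals $z(b_j)$ on $\pi_l(R')$, then the set $Z$ in \eqref{eq:type} contains $R'$.
So $p(C,Z,\iota)$ is free for at least $\delta I$ indices, and $\varphi\in\mathcal{T}_l$ by Lemma~\ref{lem:forced}.
Thus $\pi_l(R')$ is a certificate, and it meets $\Phi_l$.
There are $k+1$ layers and $|R'|\le k$.
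Hence there are $r\in R'$ and layers $l<l'$ with
\begin{equation}\label{eq:agree}
\pi_l(r)\in\Phi_l\qquad\text{and}\qquad\pi_{l'}(r)\in\Phi_{l'} .
\end{equation}

By averaging, we can fix $l<l'$ and all random choices except the edge $ab$ numbered $j_i+l'$, so that \eqref{eq:agree} holds for some $r\in R$ with probability at least $1/(2(k+1)^2)$ over this uniform edge.
Now $\Phi_l$ is a function of $a$ alone, and $\Phi_{l'}$ is a function of $b$ alone.
Label $a$ by coordinate $l'$ of a uniform element of $\Phi_l$, and label $b$ independently by coordinate $l'$ of a uniform element of $\Phi_{l'}$.
The $l'$th coordinates of $\pi_l(r)$ and $\pi_{l'}(r)$ are $r_{l'}$ and $\pi_{ab}(r_{l'})$.
So the expected fraction of satisfied edges is at least
\[
\frac1{2(k+1)^2(kQ^k)^2}>\eps .
\]
Consequently, if no labelling satisfies more than an $\eps$ fraction of the edges, every solution costs more than $K|\cS|$.
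With Lemma~\ref{lem:yes} and Theorem~\ref{thm:lc}, this completes the proof.
\end{proof}

\end{document}
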